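\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Olog}{\Omega_{\log}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\dv}{div}
\newcommand{\Picstr}{\Pic^{\rm str}}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
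\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newcommand{\numero}{\refstepcounter{thm}\noindent{\bf \thethm\ }}

\title{Iterative differential Galois groups\\
on affine curves over $\overline{\FF}_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all the linear algebraic groups which occur as Galois groups of stratified bundles on a given smooth affine curve over $\overline{\FF}_p$. The answer involves Hasse--Witt invariants of covers of degree prime to $p$. It yields a corrected form of the differential Abhyankar conjecture over this field, and shows that the original form fails on every affine curve of genus zero.
\bigskip

\noindent Keywords: iterative derivation, stratified bundle, differential Galois group, Abhyankar's conjecture, logarithmic differential, Hasse--Witt invariant.

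\noindent {\sc MSC: 12H05, 14H30, 14F10, 14G17.}
\end{abstract}

\section*{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$ and $U$ a smooth connected affine curve over $k$. A {\em stratified bundle} on $U$ is a vector bundle with an action of the full ring of differential operators. Equivalently, it is an iterative differential module over $k(U)$ without singularities on $U$. Its Galois group is a reduced linear algebraic group, and the groups obtained in this way are called {\em realizable} on $U$. The inverse problem asks for the list of these groups.
\smallskip

Let $p(G)$ be the closed subgroup of $G$ generated by the unipotent elements. The {\em differential Abhyankar conjecture} of Matzat and van der Put \cite{MvdP} is the statement
\begin{equation}\label{eq:DAC}
G\ \text{is realizable on}\ U\quad\Longleftrightarrow\quad G/p(G)\ \text{is realizable on}\ U.
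\end{equation}
For finite groups this is the theorem of Raynaud and Harbater \cite{Ray,Har}. Connected groups are treated in \cite{MvdP,Ros}, and further partial answers are given in \cite{vdP}. If one may remove points from $U$ at will, then every group occurs \cite{MvdP}, and every embedding problem with reduced kernel has a proper solution \cite{Ern}. However, R\"oscheisen \cite{Ros} found that (\ref{eq:DAC}) fails for $\GG_m\rtimes\ZZ/2$ on the affine line over $\overline{\FF}_2$. To our knowledge, the list of realizable groups over $\overline{\FF}_p$ has not been determined for any affine curve.
\smallskip

Here we solve the inverse problem for all affine curves over $k=\overline{\FF}_p$. The solution is expressed in terms of logarithmic derivatives. Let $\sigma$ be a representation of the \'etale fundamental group $\pi_1(U)$ on a finite $\FF_p$-vector space, trivialized by a connected Galois cover $V\to U$. Let $\Olog(V)$ be the finite group of the regular forms on $V$ of the shape $df/f$, and put
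$$ h(\sigma):=\dim_{\FF_p}\Hom_{\pi_1(U)}(\sigma,\Olog(V)). $$
Given $G$, write $H=G/G^0$. We call an irreducible $\QQ[H]$-submodule $W$ of $X^*(G^0)\otimes\QQ$ {\em critical} if $p(H)$ acts on it through a $p$-group. In that case its semisimplified reduction $\overline W$ modulo $p$ is a representation of the prime-to-$p$ group $H/p(H)$. Over $k=\overline{\FF}_p$ we obtain three results:
\begin{itemize}
\item[(I)] $G$ is realizable on $U$ if and only if there is a surjection $\psi:\pi_1(U)\to H/p(H)$ such that $h(\psi^*\overline W)>0$ for every critical $W$ (see Theorem \ref{thm:main}). In particular, $G$ is realizable on $\Aff^1$ if and only if $H=p(H)$ and there is no critical $W$ (see Corollary \ref{cor:line}).
\item[(II)] If a normal subgroup $N$ of $G$ is realizable on $\Aff^1$, then $G$ is realizable on $U$ if and only if $G/N$ is (see Corollary \ref{cor:corrected}). This is the corrected form of (\ref{eq:DAC}).
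\item[(III)] Statement (\ref{eq:DAC}) holds whenever $p(H)$ has no quotient of order $p$ (see Corollary \ref{cor:flat}). For every $p$ and every affine curve of genus $0$, it fails for some $G$ (see Corollary \ref{cor:failure}).
\end{itemize}
There are finitely many $\psi$ to test in (I), and each test is a computation with the Cartier operator of a tame cover. Unlike the list of finite Galois groups, the list in (I) depends on the moduli of $U$ (see Example \ref{ex:moduli}).
\smallskip

Several of our tools come from earlier work. The construction of iterative differential modules from sequences of gluing matrices, and the description of those of rank one, go back to \cite{Gie,MvdP}. Finite supplements of $G^0$ are used as in \cite{MvdP,Ern}. The projectivity of $\Olog(V)$ is due to Nakajima \cite{Nak}. Proposition \ref{prop:patch} is a version of the patching construction of \cite{Ray,Har,Pop}; we prove it because we need to keep track of inertia groups.
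\medskip

The paper has two sections. Section 1 fixes the notation and collects what we need on stratified bundles, logarithmic differentials and twisted unipotent groups. In Section 2 we first find which \'etale $H$-covers extend to a realization of $G$. We then construct covers whose Hasse--Witt invariants are non-zero wherever there is a choice, and deduce (I), (II) and (III).

\section{Notations and preliminaries}

\subsection{Notations}

\noindent $k=\overline{\FF}_p$. Algebraic groups are affine and smooth over $k$, and their subgroups are taken reduced. A {\em quotient} of $G$ is the target of any surjective homomorphism from $G$.
\smallskip

\noindent $G^0$, $X^*(G)$: the identity component and the character group of $G$.
\smallskip

\noindent $p(G)$: as in the introduction. A finite group $H$ is {\em quasi-$p$} if $p(H)=H$.
\smallskip

\noindent $U=\Spec A$: a smooth connected affine curve over $k$, with base point $u$ and smooth completion $X$.
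\smallskip

\noindent $U_n=\Spec A^{p^n}$, and $\Fr:U_n\to U_{n+1}$ is the $k$-morphism given by the inclusion. The image of $u$ in $U_n$ is also written $u$.
\smallskip

\noindent $M_\QQ=M\otimes_\ZZ\QQ$, for an abelian group $M$.
\smallskip

\noindent $\overline W$: the semisimplification of $\Lambda/p\Lambda$, where $W$ is a finite-dimensional $\QQ$-representation of a finite group and $\Lambda\subset W$ is any stable lattice.

\subsection{\'Etale covers and stratified bundles}

\numero\label{num:etale} We will use the following theorems.
\begin{enumerate}
\item[(i)] The fundamental group of a smooth connected affine curve over any algebraically closed field is projective: homomorphisms to finite groups lift along surjections of finite groups \cite{Ser90}.
\item[(ii)] The maximal prime-to-$p$ quotient of $\pi_1(U)$ is the free pro-prime-to-$p$ group on $2g+r-1$ generators, where $g$ is the genus of $X$ and $r=\sharp(X\setminus U)$ \cite[XIII, 2.12]{SGA1}.
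\item[(iii)] Every quasi-$p$ group $Q$ is the group of a connected \'etale Galois cover of $\Aff^1$ \cite{Ray}.
\end{enumerate}
In (iii) we may require that some inertia group at infinity lie in a given Sylow $p$-subgroup of $Q$. Indeed, pulling back by $w\mapsto w^m$, for a suitable $m$ prime to $p$, removes the tame part of the inertia by Abhyankar's lemma. The cover stays connected because $Q$ has no non-trivial quotient of order prime to $p$.
\medskip

\numero\label{num:strat} By \cite[Theorem 1.3]{Gie}, a stratified bundle on $U$ is the same as a sequence of vector bundles $E_n$ on $U_n$ with isomorphisms $\Fr^*E_{n+1}\simeq E_n$. With the fibre functor at $u$, these form a neutral Tannakian category. Its group scheme $\Pi(U)$ is reduced, and its group of components is $\pi_1(U)$ \cite{dS}. The realizable groups are the algebraic quotients of $\Pi(U)$ (cf.\ \cite{vdP}). In particular, a quotient of a realizable group is realizable. The group $X^*(\Pi(U))$ is the group $\Picstr(U)$ of isomorphism classes of stratified line bundles.

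Let $V=\Spec B\to U$ be a connected \'etale Galois cover with group $H$. Stratified bundles on $V$ are the modules over the algebra $B$ in the category of stratified bundles on $U$. This algebra corresponds to the algebra of functions on $H$, whose modules in the category of representations of $\Pi(U)$ are the representations of $\ker(\Pi(U)\to H)$. So we have an exact sequence
\begin{equation}\label{eq:exact}
1\to\Pi(V)\to\Pi(U)\to H\to1,
\end{equation}
and conjugation induces the natural action of $H$ on $\Picstr(V)$.
\medskip

\numero\label{num:torsors} A {\em stratified $G$-torsor} is a sequence of $G$-torsors $\cP_n$ on $U_n$ with isomorphisms $\alpha_n:\Fr^*\cP_{n+1}\to\cP_n$. By Tannakian duality, stratified $G$-torsors trivialized at $u$ correspond to homomorphisms $\rho:\Pi(U)\to G$.

Let $M$ be a closed subgroup of $G$. A section $s$ of $\cP_0/M$ {\em descends to level $n$} if it is the pullback, through $\alpha_0,\dots,\alpha_{n-1}$, of a section $s_n$ of $\cP_n/M$. Such an $s_n$ is unique, since $\Fr$ is faithfully flat. We call $s$ {\em horizontal} if it descends to every level. If the image of $\rho$ lies in $M$, then the torsor is induced from a stratified $M$-torsor, and so $\cP_0/M$ has a horizontal section.

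\begin{lemma}\label{lem:unique}
Two horizontal sections of $\cP_0/M$ with the same value at $u$ are equal.
\end{lemma}

\begin{proof}
Their descents to level $n$ agree at $u$. Hence the two sections agree on the fibre of $U\to U_n$ over $u$, which is $\Spec A/\mathfrak m_u^{p^n}$. Their equalizer is a closed subscheme of $U$ containing all these subschemes, and so it is $U$.
\end{proof}

\subsection{Logarithmic differentials}

Let $V$ be a smooth connected affine curve with smooth completion $\overline V$. The Cartier operator $\cC$ on $\Omega^1(V)$ is $p^{-1}$-linear, and its fixed points form the group
$$ \Olog(V)=\{\omega\in\Omega^1(V)\ |\ \omega=df/f\ \text{for some}\ f\in k(V)^\times\} $$
(see \cite{Ser58}). These forms have at most simple poles on $\overline V$. Taking residues, one sees that
\begin{equation}\label{eq:dim}
\dim_{\FF_p}\Olog(V)=\gamma(\overline V)+\sharp(\overline V\setminus V)-1,
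\end{equation}
where $\gamma$ denotes the $p$-rank. Since $\cC$ does not increase pole orders, $\Omega^1(V)$ is a union of finite-dimensional $\cC$-stable subspaces. Their Fitting decompositions give a canonical decomposition
\begin{equation}\label{eq:fitting}
\Omega^1(V)=\left(\Olog(V)\otimes_{\FF_p}k\right)\oplus\Omega^1(V)_{\rm nil},
\end{equation}
with $\cC$ bijective on the first summand and locally nilpotent on the second.

\begin{lemma}[cf.\ \cite{Nak}]\label{lem:proj}
If $V=\Spec B\to U$ is a connected \'etale Galois cover with group $H$, then $\Olog(V)$ is a projective, and hence injective, $\FF_p[H]$-module.
\end{lemma}

\begin{proof}
The $A[H]$-module $B$ is projective, and so $\Omega^1(V)=\Omega^1(U)\otimes_AB$ is projective over $k[H]$. The decomposition (\ref{eq:fitting}) is $H$-stable, and projectivity descends from $k[H]$ to $\FF_p[H]$.
\end{proof}

\begin{defi}\label{def:h}
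Let $\sigma$ be a continuous representation of $\pi_1(U)$ on a finite $\FF_p$-vector space, factoring through the group $H$ of a cover $V$ as above. Its {\em Hasse--Witt invariant} is $h(\sigma)=\dim_{\FF_p}\Hom_H(\sigma,\Olog(V))$.
\end{defi}

This does not depend on $V$, because $\Olog$ is the fixed space of $\cC$ and so commutes with taking Galois invariants. By Lemma \ref{lem:proj}, $h$ is additive in exact sequences.
\medskip

\numero\label{num:AS} The finite projective $A$-module $\cE=(\sigma\otimes_{\FF_p}B)^H$ carries the $p$-linear map $\Phi$ induced by $b\mapsto b^p$. For every $A$-algebra $A'$, the Artin--Schreier sequence gives
$$ H^1_{\text{\rm \'et}}(\Spec A',\sigma)=(\cE\otimes_AA')/(\Phi-1)(\cE\otimes_AA'). $$
The same holds for a local system on any affine scheme of characteristic $p$.

\begin{lemma}\label{lem:local}
Suppose that a non-zero class in $H^1(\pi_1(U),\sigma)$ restricts to zero on the inertia groups at all the points of $X\setminus U$. Then $h(\sigma)>0$.
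\end{lemma}

\begin{proof}
For $x\in X\setminus U$, let $K_x$ be the completion of $k(U)$ at $x$. Represent the class by $e\in\cE$. By hypothesis, $e=(\Phi-1)e_x$ for some $e_x\in\cE\otimes_AK_x$. On the space $\cE^*\otimes_A\Omega^1(U)=\Hom_H(\sigma,\Omega^1(V))$ consider the linear form
$$ \lambda(\omega)=\sum_{x\in X\setminus U}\Res_x\langle e_x,\omega\rangle. $$
We have $\cC\langle\Phi e_x,\omega\rangle=\langle e_x,\cC\omega\rangle$ and $(\Res_x\cC\eta)^p=\Res_x\eta$. Therefore
$$ \lambda(\cC\omega)^p=\sum_x\Res_x\langle\Phi e_x,\omega\rangle=\lambda(\omega)+\sum_x\Res_x\langle e,\omega\rangle=\lambda(\omega), $$
by the residue theorem.

Assume that $h(\sigma)=0$. By (\ref{eq:fitting}), $\cC$ is then locally nilpotent on $\Hom_H(\sigma,\Omega^1(V))$, and so $\lambda=0$. By Serre duality, the orthogonal of $\cE^*\otimes_A\Omega^1(U)$ in $\bigoplus_x\cE\otimes_AK_x$ is $\cE$. Thus all the $e_x$ come from one element $e'\in\cE$. Then $e=(\Phi-1)e'$ and the class is zero, a contradiction.
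\end{proof}

\subsection{Two lemmas on algebraic groups}

\begin{lemma}\label{lem:split}
If $G$ is an extension of a finite group $H$ by a torus $T$, then $T\rtimes H$ is a quotient of $G$.
\end{lemma}

\begin{proof}
The class of the extension in $H^2(H,T(k))$ is killed by $m=\sharp H$. Hence its pushout along the surjection $T\to T$, $t\mapsto t^m$, is split.
\end{proof}

\begin{lemma}\label{lem:interp}
Let an algebraic group $L$ act by automorphisms on a connected unipotent group $N$. Let $\cQ$ be an $L$-torsor on $U$, and let $\cN=\cQ\times^LN$ be the twisted group scheme. Then $\cN$ has a section over $U$ with arbitrarily prescribed values on any finite set $Z\subset U(k)$.
\end{lemma}

\begin{proof}
We work on the small \'etale site of $U$, on which $\cQ$ is locally trivial. Let $\cN_Z$ be the sheaf of the sections of $\cN$ which are trivial above $Z$. The sections with the prescribed values form an $\cN_Z$-torsor, and so it suffices to show that $H^1(U,\cN_Z)$ is trivial.

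The derived series, refined by the images of multiplication by powers of $p$, is an $L$-stable filtration of $N$ by connected subgroups whose successive quotients are of the form $\GG_a^m$. By smoothness, an exact sequence of such groups gives an exact sequence of the corresponding sheaves $\cN_Z$. So we may assume that $N=\GG_a^m$. The action of $L$ need not be linear.

Let $\cH$ be the sheaf of the homomorphisms $f:\GG_a\to\cN$ which are zero on the fibres above $Z$. It is an $\OO$-module, with $(af)(x)=f(ax)$. Where $\cQ$ is trivial, $f$ is a finite sum $\sum_ie_ix^{p^i}$ with $e_i\in I_Z^{\oplus m}$, where $I_Z$ is the ideal sheaf of $Z$. Thus $\cH$ is locally the direct sum of the direct images of $I_Z^{\oplus m}$ under the powers of the absolute Frobenius, and so it is quasi-coherent. In the same local description, $\sum_ie_i=0$ holds exactly when $f(x)=g(x^p-x)$ for some section $g$ of $\cH$. This gives an exact sequence of abelian sheaves
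$$ 0\to\cH\xrightarrow{\ g\mapsto g(x^p-x)\ }\cH\xrightarrow{\ f\mapsto f(1)\ }\cN_Z\to0. $$
Since $U$ is affine, $H^1(U,\cH)=H^2(U,\cH)=0$, and hence $H^1(U,\cN_Z)=0$.
\end{proof}

\section{Main results}

\subsection{Stratified line bundles versus logarithmic differentials}

In this subsection $V=\Spec B\to U$ is a connected \'etale Galois cover with group $H$. We regard $H$-modules as representations of $\pi_1(U)$.

\begin{prop}\label{prop:pic}
Let $W$ be an irreducible $\QQ[H]$-module. The $\QQ$-vector space $\Hom_H(W,\Picstr(V)_\QQ)$ is zero if $h(\overline W)=0$, and infinite-dimensional if $h(\overline W)>0$.
\end{prop}

\begin{proof}
Since $V$ is affine, $\Pic(V)$ is a quotient of the group of $k$-points of the Jacobian of $\overline V$. So it is divisible and, because $k=\overline{\FF}_p$, torsion. Put
$$ \St_n=\{f\in k(V)^\times\ |\ p^n\ \text{divides}\ \dv_Vf\}/k(V)^{\times p^n},\qquad \St=\varprojlim\St_n. $$
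A stratification of $\OO_V$ is a decreasing sequence of invertible $B^{p^n}$-submodules $E_n\subset B$ with $E_n\otimes_{B^{p^n}}B=B$. A non-zero element of $E_n$ is locally a unit times a $p^n$-th power, and it defines a class in $\St_n$ which depends only on $E_n$. Conversely, $(f_n)\in\St$ gives the stratification $E_n=B\cap f_nk(V)^{p^n}$. So $\St$ is the group of stratifications of $\OO_V$, and there is an $H$-equivariant exact sequence
$$ B^\times/k^\times\to\St\to\Picstr(V)\to\Pic(V). $$
The first group is finitely generated and the last one is torsion. Hence $\Picstr(V)_\QQ$ is the quotient of $\St_\QQ$ by a finite-dimensional $\QQ[H]$-submodule.

We claim that the logarithmic derivative $(f_n)\mapsto df_1/f_1$ gives an exact sequence
\begin{equation}\label{eq:St}
0\to\St\xrightarrow{\ p\ }\St\to\Olog(V)\to0.
\end{equation}
Clearly it identifies $\St_1$ with $\Olog(V)$. If $\dv_Vf=p^nD$, the divisibility of $\Pic(V)$ gives a function $g$ such that $p$ divides $D+\dv_Vg$. Then $fg^{p^n}$ lifts the class of $f$ to $\St_{n+1}$. So the transition maps are onto, which gives exactness on the right. If $f_1$ is a $p$-th power, then so is every $f_n$, and $(f_{n+1}^{1/p})_n$ is a $p$-th root of $(f_n)$ in $\St$. Finally, if $f_{n+1}^p$ is a $p^{n+1}$-th power, then $f_{n+1}$ is a $p^n$-th power, and so is $f_n$. This proves the claim.

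Each $\St_n$ is a quotient of $\St/p^n\St$, which is finite by (\ref{eq:St}). Thus $\St$ is a torsion-free abelian pro-$p$ group with $\St/p\St$ finite, that is, a free $\ZZ_p$-module of finite rank.

Let $\Lambda\subset W$ be a stable lattice and $M=\Hom_\ZZ(\Lambda,\St)$. The $\FF_p[H]$-module $M/pM=\Hom(\Lambda/p\Lambda,\Olog(V))$ is projective by Lemma \ref{lem:proj}. So multiplication by $p$ is onto on the finite $p$-group $H^1(H,M)$, which must vanish. It follows that $M^H/pM^H=(M/pM)^H$, and the latter has dimension $h(\overline W)$. Therefore
$$ \Hom_H(W,\St_\QQ)\simeq\QQ_p^{\,h(\overline W)}. $$
The space in the statement is the quotient of this one by a subspace of finite dimension over $\QQ$, whereas $\QQ_p$ has infinite dimension over $\QQ$.
\end{proof}

\begin{cor}\label{cor:tori}
Let $S$ be a torus with an action of $H$. If $h(\overline W)>0$ for every irreducible submodule $W\subset X^*(S)_\QQ$, then $S\rtimes H$ is realizable on $U$.
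\end{cor}

\begin{proof}
Proposition \ref{prop:pic} gives an equivariant injection $X^*(S)_\QQ\to\Picstr(V)_\QQ$. A non-zero multiple of it lifts to a homomorphism $X^*(S)\to\Picstr(V)$. The sum of the $H$-translates of this lift is equivariant and injective, and so it defines a surjection $\Pi(V)\to S$ compatible with conjugation by $\Pi(U)$. Pushing out (\ref{eq:exact}), we realize an extension of $H$ by $S$. We conclude by Lemma \ref{lem:split}.
\end{proof}

\subsection{From \'etale covers to algebraic groups}

\begin{prop}\label{prop:unip}
Let $G=N\rtimes L$, where $N$ is generated by connected unipotent subgroups normalized by $L$. If $L$ is realizable on $U$, then so is $G$.
\end{prop}

\begin{proof}
Let $(\cQ_n)$ be the stratified $L$-torsor of a surjection $\Pi(U)\to L$, and let $(\cP_n,\alpha_n)$ be the induced stratified $G$-torsor. The group scheme $\cN_n=\cQ_n\times^LN$ acts on $\cP_n$ by automorphisms which induce the identity on $\cP_n/N=\cQ_n$. So every sequence $\nu=(\nu_n)$, with $\nu_n\in\cN_n(U_n)$, gives a stratified $G$-torsor
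$$ \cP^\nu=(\cP_n,\ \nu_n\circ\alpha_n), $$
and the image of the associated homomorphism $\rho^\nu:\Pi(U)\to G$ maps onto $L$.

Consider the pairs $(M,s)$, where $M\neq G$ is a closed subgroup with $NM=G$ and $s$ is a section of $\cP_0/M$ over $U$. By \ref{num:torsors}, if $\rho^\nu$ is not onto, then $s$ is horizontal for $\cP^\nu$ for one of these pairs. As $k$ is countable, there are only countably many pairs. We can therefore construct a $\nu$ for which $\rho^\nu$ is onto by applying the following claim to each pair in turn.
\smallskip

{\em Claim. Given $(M,s)$ and $\nu_0,\dots,\nu_{n-1}$, we can choose finitely many further terms so that $s$ is not horizontal for $\cP^\nu$, whatever the remaining terms are.}
\smallskip

If $s$ does not descend to level $n$, there is nothing to do. Otherwise let $s_n$ be its descent, and choose a point $u'\neq u$ of $U_n$. The group $N$ acts transitively on $G/M$, which has more than one point. Hence, after trivializing $\cQ_n$ at $u'$, one of the given unipotent subgroups contains an element which moves $s_n(u')$. By Lemma \ref{lem:interp}, applied to this subgroup on the curve $U_n$, there is a $\mu\in\cN_n(U_n)$ with
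$$ \mu(u)=1,\qquad \mu s_n\neq s_n. $$
By Lemma \ref{lem:unique}, the sections $s_n$ and $\mu s_n$ cannot both be horizontal for $(\cP_m,\alpha_m)_{m\geq n}$. Choose $\nu_n\in\{1,\mu^{-1}\}$ such that $\nu_n^{-1}s_n$ is not. Then there is an $n'>n$ such that $\nu_n^{-1}s_n$ does not descend to level $n'$ through $\alpha_n,\dots,\alpha_{n'-1}$. Taking $\nu_m=1$ for $n<m<n'$ proves the claim.
\end{proof}

\begin{thm}\label{thm:cover}
Let $G$ be an algebraic group and $H=G/G^0$. Then $G$ is realizable on $U$ if and only if there is a surjection $\varphi:\pi_1(U)\to H$ such that $h(\varphi^*\overline W)>0$ for every irreducible submodule $W\subset X^*(G^0)_\QQ$.
\end{thm}

\begin{proof}
A surjection $\Pi(U)\to G$ induces a surjection $\varphi:\pi_1(U)\to H$. Let $V$ be the corresponding cover. By (\ref{eq:exact}), $\Pi(V)$ maps onto $G^0$, and so $X^*(G^0)$ embeds equivariantly in $\Picstr(V)$. Proposition \ref{prop:pic} shows that the condition is necessary.

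Conversely, let $\varphi$ be given. Choose a maximal torus $T$ of $G^0$ and a Borel subgroup $B^+\supset T$. Let $B^-\supset T$ be the Borel subgroup which is opposite to $B^+$ modulo the unipotent radical $R_u$ of $G^0$. The unipotent radicals $N^\pm$ of $B^\pm$ generate the inverse image $N$ of the derived group of $G^0/R_u$. This subgroup is normal in $G$, and $G^0/N$ is a torus with character group $X^*(G^0)$.

By the conjugacy theorems, every component of $G$ contains an element which normalizes both $T$ and $B^+$. Choose one in each component. As $k=\overline{\FF}_p$, these elements generate a finite group $H_1$, and $H_1$ maps onto $H$. By \ref{num:etale}\,(i), $\varphi$ lifts to $H_1$. Replacing $H_1$ by the image of the lift, we may assume that $\pi_1(U)$ maps onto $H_1$.

The group $H_1$ normalizes $T$, $N^+$ and $N^-$. By complete reducibility of its action on the rational cocharacters of $T$, there is an $H_1$-stable subtorus $S\subset T$ such that $S\to G^0/N$ is an isogeny. Then $X^*(S)_\QQ\simeq X^*(G^0)_\QQ$ as representations of $\pi_1(U)$. So $L=S\rtimes H_1$ is realizable by Corollary \ref{cor:tori}, and $N\rtimes L$ is realizable by Proposition \ref{prop:unip}. Multiplication maps $N\rtimes L$ onto $G$.
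\end{proof}

\subsection{Covers with non-zero Hasse--Witt invariants}

When $p$ divides the order of $H$, the condition in Theorem \ref{thm:cover} ranges over wildly ramified covers, which move in families. We now show how to make an optimal choice among them.

\begin{prop}\label{prop:patch}
Let $\Gamma$ be a finite group generated by subgroups $J$, $Q_1$, $Q_2$, and let $\Gamma_1$ be a normal subgroup containing $Q_1$ and $Q_2$. Assume that $Q_1$ and $Q_2$ are quasi-$p$, and that they have a common Sylow $p$-subgroup $P_0$ which is a normal subgroup of $J$. Let $\chi:\pi_1(U)\to J/P_0$ be a surjection. Then there is a surjection $\pi_1(U)\to\Gamma$ which agrees with $\chi$ in $\Gamma/\Gamma_1$ and maps every inertia group into a conjugate of $J$.
\end{prop}

\begin{proof}
Let $K$ be the completion of an algebraic closure of $k((t))$. We use rigid geometry over $K$, for which we refer to \cite{FvdP}. Choose distinct points $u_1,u_2\in U(k)$ with local parameters $z_1,z_2$, and put $U'=U\setminus\{u_1,u_2\}$. The residue class of $u_i$ in $X_K$ is the open disc $|z_i|<1$. Inside it consider
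$$ D_i=\{|z_i|\leq|t|\},\qquad C_i=\{|z_i|=|t|\}. $$
Let $D_0$ be the complement in $X_K$ of the two discs $|z_i|<|t|$. Then $\{D_0,D_1,D_2\}$ is an admissible covering, with $D_0\cap D_i=C_i$ and $D_1\cap D_2=\emptyset$. We write $\pi_1(C_i)$ for the fundamental group of $\Spec\OO(C_i)$.
\medskip

{\em Step 1: the covers of the discs.} By \ref{num:etale}, there is a connected \'etale $Q_i$-cover of $\Spec k[w]$ having an inertia group at infinity inside $P_0$. Let $Y_i\to D_i$ be its pullback by $w=z_i/t^2$. It is connected over the smaller disc $|w|\leq1$, where its reduction is the given cover, and so $Y_i$ is connected.

On $C_i$ we have $|1/w|<1$, so that $k[w]\to\OO(C_i)$ factors through $k((1/w))$. Hence $Y_i|_{C_i}$ is given by a homomorphism $\iota_i:\pi_1(C_i)\to P_0$. Let $I_i$ be its image and $T_i\to C_i$ the corresponding connected $I_i$-cover. Notice also that $A\to\OO(D_i)$ factors through $k[[z_i]]$. So the cover defined by $\chi$ is trivial over $D_i$.
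\medskip

{\em Step 2: approximation.} We claim that, for every finite $\FF_p$-representation $\sigma$ of $\pi_1(U'_K)$, the restriction map
\begin{equation}\label{eq:runge}
H^1(\pi_1(U'_K),\sigma)\to H^1(\pi_1(C_1),\sigma)\oplus H^1(\pi_1(C_2),\sigma)
\end{equation}
is onto. Given integers $j$ and $m\gg0$, the Chinese remainder theorem provides $f\in\OO(U')$ with $f\equiv z_1^j$ modulo $z_1^m$ at $u_1$, and $f\equiv0$ modulo $z_2^m$ at $u_2$. The expansions of $f$ have coefficients in $k$, and so $f$ differs from $(z_1^j,0)$ by at most $|t|^m$ on $C_1\sqcup C_2$. The same holds with the two indices exchanged. Thus $\OO(U'_K)$ is dense in $\OO(C_1)\times\OO(C_2)$.

Let $(\cE,\Phi)$ be attached to $\sigma$ as in \ref{num:AS}. Then $\cE$ is dense in the Banach module $\cE'=\bigoplus_i\cE\otimes\OO(C_i)$. The subgroup $(\Phi-1)\cE'$ is open, because $-\sum_{n\geq0}\Phi^ne$ converges to a preimage of $e$ when $e$ is small. So $\cE$ maps onto $\cE'/(\Phi-1)\cE'$, which proves the claim.
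\medskip

{\em Step 3: the outer cover.} We construct a lift $\theta:\pi_1(U'_K)\to J$ of $\chi$ whose restriction to $\pi_1(C_i)$ is conjugate to $\iota_i$, for $i=1,2$. Choose characteristic subgroups $P_0\supset P_1\supset\dots\supset P_l=1$ with elementary abelian quotients. By Step 1, $\chi$ solves the problem modulo $P_0$.

Suppose that $\theta_j$ solves it modulo $P_j$. By \ref{num:etale}\,(i), $\theta_j$ lifts to $J/P_{j+1}$. On $\pi_1(C_i)$, this lift and a suitable conjugate of $\iota_i$ agree modulo $P_j$. So they differ by a $1$-cocycle with values in $\sigma=P_j/P_{j+1}$, on which the fundamental groups act through $\theta_j$. By (\ref{eq:runge}), we can multiply the lift by a global cocycle so that both differences become coboundaries. This solves the problem modulo $P_{j+1}$, and $\theta$ is obtained by induction.

Let $Y\to X_K$ be the normalization of $X_K$ in the $J$-cover defined by $\theta$, and put $Y_0=Y|_{D_0}$. The curve $Y/P_0$ is the base change to $K$ of the connected cover defined by $\chi$. It is obtained from $Y_0/P_0$ by attaching discs along connected circles, and so $Y_0/P_0$ is connected.
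\medskip

{\em Step 4: gluing.} The covers $\Ind_J^\Gamma Y_0$ and $\Ind_{Q_i}^\Gamma Y_i$ both restrict to $\Ind_{I_i}^\Gamma T_i$ over $C_i$. We glue them along these identifications. By rigid GAGA, we get a smooth projective curve $\widetilde X$, finite over $X_K$, which is a $\Gamma$-torsor over $U_K$. The stabilizer of each of its points lies in a conjugate of $J$.

The subspaces $Y_0$ and $Y_i$ of $\widetilde X$ both contain $T_i$. The connected component of $\widetilde X$ containing $Y_1$ is stable under $Q_1$, and so under $P_0$. It meets $Y_0$, and $P_0$ permutes the components of $Y_0$ transitively. Hence it contains $Y_0$, and then also $Y_2$. It is therefore stable under $J$, $Q_1$ and $Q_2$, and $\widetilde X$ is connected.

The cover $\widetilde X/\Gamma_1$ and the $\Gamma/\Gamma_1$-cover defined by $\chi$ are isomorphic over $D_0$, and both are trivial over $D_1$ and $D_2$. As the $C_i$ are connected, the isomorphism extends to $X_K$.
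\medskip

{\em Step 5: specialization.} The curve $\widetilde X$, its $\Gamma$-action, its map to $X_K$ and the last isomorphism are defined over a finitely generated $k$-subalgebra of $K$. After inverting an element of this algebra, we have a smooth projective family of geometrically connected curves which are $\Gamma$-torsors over $U$. We may also assume that every subgroup of $\Gamma$ without fixed points on the generic fibre has none on any fibre. Any closed fibre gives the required surjection.
\end{proof}

\begin{thm}\label{thm:HW}
Let $H$ be a finite group and $P=p(H)$. Every surjection $\psi:\pi_1(U)\to H/P$ lifts to a surjection $\varphi:\pi_1(U)\to H$ such that $h(\varphi^*\sigma)>0$ for every simple $\FF_p[H]$-module $\sigma$ on which $P$ acts non-trivially.
\end{thm}

\begin{proof}
Let $P_0$ be a Sylow $p$-subgroup of $P$. By the Frattini argument, $N_H(P_0)$ maps onto $H/P$, and so $\psi$ lifts to a homomorphism $\psi_1:\pi_1(U)\to N_H(P_0)$. Let $J$ be the product of $P_0$ and the image of $\psi_1$, and let $\chi:\pi_1(U)\to J/P_0$ be the induced surjection. We have $JP=H$.

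Let $\Sigma$ be the direct sum of the modules $\sigma$ in the statement, one from each isomorphism class. For each of them $\sigma^P=0$, because $P$ is normal, and $\sigma^{P_0}\neq0$, because $P_0$ is a $p$-group. Choose $v\in\Sigma^{P_0}$ with all its components non-zero, and put
$$ \Gamma=\Sigma\rtimes H,\qquad \Gamma_1=\Sigma\rtimes P,\qquad Q_1=P,\qquad Q_2=vPv^{-1}. $$
As $v$ commutes with $P_0$, the latter is a Sylow subgroup of both $Q_1$ and $Q_2$. The subgroup generated by $J$, $Q_1$ and $Q_2$ contains $H$. So it has the form $\Sigma'\rtimes H$, and $\Sigma'$ contains $v-gv$ for all $g\in P$. Thus $\Sigma'$ projects non-trivially to every $\sigma$. These modules being simple and pairwise non-isomorphic, we get $\Sigma'=\Sigma$.

Proposition \ref{prop:patch} now gives a surjection $(c,\varphi):\pi_1(U)\to\Sigma\rtimes H$, where $\varphi$ lifts $\psi$ and $c$ is a $1$-cocycle. The component $c_\sigma$ is not a coboundary, since $\pi_1(U)$ maps onto $\sigma\rtimes H$. It is a coboundary on each inertia group, since that group is mapped into a conjugate of $H$. By Lemma \ref{lem:local}, $h(\varphi^*\sigma)>0$.
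\end{proof}

\subsection{The realizable groups}

Let $G$ be an algebraic group, $H=G/G^0$ and $P=p(H)$. Let $R$ be the smallest normal subgroup of $P$ such that $P/R$ is a $p$-group. It is normal in $H$.

\begin{defi}
An irreducible $\QQ[H]$-submodule $W\subset X^*(G^0)_\QQ$ is {\em critical} if $R$ acts trivially on it.
\end{defi}

Notice that $W$ is critical if and only if $P$ acts trivially on $\overline W$. Indeed, a normal $p$-subgroup acts trivially on every simple module in characteristic $p$. Conversely, if $P$ acts trivially on $\overline W$, then it acts on $\Lambda/p\Lambda$ through a $p$-group. It then acts on $\Lambda$ through a $p$-group too, because every finite subgroup of the kernel of ${\rm GL}(\Lambda)\to{\rm GL}(\Lambda/p\Lambda)$ is a $p$-group.

\begin{thm}\label{thm:main}
The group $G$ is realizable on $U$ if and only if there is a surjection $\psi:\pi_1(U)\to H/P$ such that $h(\psi^*\overline W)>0$ for every critical $W$.
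\end{thm}

\begin{proof}
If $G$ is realizable, compose the surjection $\varphi$ of Theorem \ref{thm:cover} with $H\to H/P$. Conversely, let $\psi$ be given, and lift it to a surjection $\varphi$ as in Theorem \ref{thm:HW}. Let $W\subset X^*(G^0)_\QQ$ be irreducible. If $W$ is critical, then $h(\varphi^*\overline W)=h(\psi^*\overline W)>0$. If it is not, then $\overline W$ has a simple summand $\sigma$ on which $P$ acts non-trivially, and $h(\varphi^*\overline W)\geq h(\varphi^*\sigma)>0$. So Theorem \ref{thm:cover} applies.
\end{proof}

\begin{cor}\label{cor:line}
\begin{enumerate}
\item[(a)] $G$ is realizable on $\Aff^1$ if and only if $H$ is quasi-$p$ and $X^*(G^0)^R=0$.
\item[(b)] $G$ is realizable on $\Aff^1\setminus\{0\}$ if and only if $H/P$ is cyclic and $\overline W$ contains the trivial representation for every critical $W$.
\end{enumerate}
\end{cor}

\begin{proof}
The affine line has no non-trivial connected Galois cover of degree prime to $p$, and $\Olog(\Aff^1)=0$. For $\Aff^1\setminus\{0\}$, such covers are the Kummer covers $y^m=x$. For them $\Olog=\FF_p\,dy/y$, with trivial Galois action.
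\end{proof}

\begin{exam}
Let $p=2$ and let $G=\GG_m^{n-1}\rtimes S_n$ be the normalizer of a maximal torus in ${\rm PGL}_n$, with $n\geq2$. Then $G=p(G)$ and $R=A_n$. So $G$ is realizable on $\Aff^1$ if and only if $n\geq3$. The case $n=2$ is the example of \cite{Ros}.
\end{exam}

\begin{exam}\label{ex:moduli}
Let $p$ be odd, $U=\PP^1\setminus\{0,1,\infty,\lambda\}$ and $H=(\ZZ/2)^3$. Let $G=T\rtimes H$, with $X^*(T)=\ZZ[H]$. For any surjection $\psi$, the modules $\psi^*\overline W$ are the eight characters of $\pi_1(U)$ of order at most $2$. By (\ref{eq:dim}), the trivial character has $h=3$, and the six characters ramified at two points have $h=2$. For the remaining one, $h$ is the $p$-rank of the elliptic curve $y^2=x(x-1)(x-\lambda)$. Hence $G$ is realizable on $U$ if and only if this elliptic curve is ordinary.
\end{exam}

Let $T^\flat$ be the quotient torus of $G^0$ with character group $X^*(G^0)^R$, and put
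$$ G^\flat=T^\flat\rtimes(H/R). $$
By Lemma \ref{lem:split}, $T^\flat\rtimes H$ is a quotient of $G$, and therefore so is $G^\flat$.

\begin{cor}\label{cor:flat}
$G$ is realizable on $U$ if and only if $G^\flat$ is. In particular, {\rm(\ref{eq:DAC})} holds if $P$ has no quotient of order $p$.
\end{cor}

\begin{proof}
The conditions of Theorem \ref{thm:main} for $G$ and for $G^\flat$ are the same. If $R=P$, then $G^\flat$ has no non-trivial unipotent element, and so it is a quotient of $G/p(G)$.
\end{proof}

\begin{cor}\label{cor:corrected}
Let $N$ be a closed normal subgroup of $G$ which is realizable on $\Aff^1$. Then $G$ is realizable on $U$ if and only if $G/N$ is.
\end{cor}

\begin{proof}
Assume that $G/N$ is realizable. The image $N'$ of $N$ in $G^\flat$ is realizable on $\Aff^1$, and so $N'/N'^0$ is quasi-$p$. Hence the image of $N'$ in $H/R$ lies in the $p$-group $P/R$. Thus $N'$ acts on the torus $N'^0\subset T^\flat$ through a $p$-group, and Corollary \ref{cor:line}\,(a) forces $N'^0=1$.

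Being finite and normal, $N'$ commutes with $T^\flat$. So $N'\cap T^\flat$ is a central subgroup of $N'$ of order prime to $p$, and its index is a power of $p$. It is therefore a direct factor, and it is trivial because $N'$ is quasi-$p$. It follows that $G^\flat/N'$ has identity component $T^\flat$, and that its group of components is the quotient of $H/R$ by a $p$-group. The conditions of Theorem \ref{thm:main} for $G^\flat/N'$ and for $G$ are then the same. They hold, since $G^\flat/N'$ is a quotient of $G/N$. The converse is clear.
\end{proof}

\begin{cor}\label{cor:failure}
Statement {\rm(\ref{eq:DAC})} holds on $U$ for all $G$ if and only if $h(\overline W)>0$ for every irreducible $\QQ$-representation $W$ of a finite prime-to-$p$ quotient of $\pi_1(U)$. This condition fails whenever $X$ has genus $0$.
\end{cor}

\begin{proof}
Suppose that the condition holds. By Theorem \ref{thm:main}, $G$ is then realizable if and only if $H/P$ is a quotient of $\pi_1(U)$. This is the case when $G/p(G)$ is realizable, because $H/P$ is a quotient of $G/p(G)$.

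Suppose now that $h(\overline W_1)=0$, where $W_1$ is an irreducible representation of a prime-to-$p$ quotient $H_1$. Let $\Delta$ be the quotient of $\pi_1(U)$ by the intersection of the kernels of all the homomorphisms to $H_1$. It is finite by \ref{num:etale}\,(ii). Since it embeds in a power of $H_1$, all the surjections $\pi_1(U)\to\Delta$ have the same kernel. Put
$$ G=T\rtimes(\ZZ/p\times\Delta),\qquad X^*(T)=\ZZ[\zeta_p]\otimes\ZZ[\Delta]. $$
As $\zeta_p-1$ is an isogeny of $T$, we have $p(G)=T\rtimes\ZZ/p$. So $G/p(G)=\Delta$ is realizable. On the other hand, $W_1$ factors through any surjection $\psi:\pi_1(U)\to\Delta$. An irreducible summand $W$ of $\QQ(\zeta_p)\otimes W_1\subset X^*(T)_\QQ$ is critical, and $h(\psi^*\overline W)\leq(p-1)h(\overline W_1)=0$. Thus $G$ is not realizable.
\smallskip

Finally, let $U=\Aff^1\setminus\{a_1,\dots,a_d\}$. If $d=0$, the trivial representation has $h=0$. Let $d\geq1$ and fix a prime $\ell\neq p$. The closure of $p^\ZZ$ in $\ZZ_\ell^\times$ contains $1+\ell^e\ZZ_\ell$ for some $e\geq1$. Choose a power $n$ of $\ell$ with $n>d\ell^e$, and consider the cyclic cover
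$$ V:\quad y^n=(x-a_1)\cdots(x-a_d) $$
together with the faithful irreducible representation $W=\QQ(\zeta_n)$ of its group. Let $\Omega_c$ be the intersection of $\Olog(V)\otimes k$ with the eigenspace $y^c\,\Omega^1(U)$. To prove that $h(\overline W)=0$, we must show that $\Omega_c=0$ for all $c\in(\ZZ/n)^\times$.

The Cartier operator maps $\Omega_{pc}$ bijectively onto $\Omega_c$. By the choice of $e$, we may therefore assume that $c=-b$ with $0<b<\ell^e$. An element $\omega=y^{-b}f(x)\,dx$ of $\Omega_{-b}$ has at most simple poles on $\overline V$. Looking above the $a_i$, we see that $f$ is a polynomial. If $f\neq0$, then at a point above infinity with ramification index $m$ the order of $\omega$ is
$$ m\left(\frac{bd}{n}-\deg f-1\right)-1<-1, $$
which is impossible. Hence $\Omega_{-b}=0$.
\end{proof}

\end{document}
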